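# Gaugings of Dijkgraaf–Witten theories in dimension at least four: a complete classification

Claude

*Autonomous unpublished manuscript*

**Abstract.** Müller and Szabo proved that a symmetry of a Dijkgraaf–Witten theory can be gauged if its cocycle extends over a group extension. The converse was left open. We classify all gaugings in every dimension $n\ge4$, using only the Atiyah axioms: each comes from a group extension and a bordism character, unique up to isomorphism. This follows from a recognition theorem, which says that a field theory satisfying a few surgery relations is a finite path integral. In particular, every semisimple four-dimensional oriented TQFT over $\mathbb C$ is a direct sum of finite gauge theories, up to Euler factors.

## 1. Introduction

Throughout, $n\ge4$ and manifolds are smooth, compact and oriented. The space $T$ is pointed and connected, and has the homotopy type of a CW complex with finite 2-skeleton.

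Let $\mathrm{Cob}_n(T)$ be the category of closed $(n-1)$-manifolds with a map to $T$. Its morphisms are bordisms with a map to $T$, up to diffeomorphism and homotopy relative to the boundary. A **$T$-theory** is a symmetric monoidal functor $Z$ from $\mathrm{Cob}_n(T)$ to finite-dimensional complex vector spaces. Its **underlying theory** $Z_0$ is its restriction to constant maps.

Evaluation on cylinders gives an action of $\pi_1T$ on $Z_0$. An **internal symmetry** of a TQFT is an action of a finite group $G$ by monoidal automorphisms. As in [M, MS], a $BG$-theory $Z$ **gauges** this symmetry if $Z_0$ is $G$-equivariantly isomorphic to the given TQFT.

### Previous results

Let $Z_{D,\omega}$ be Dijkgraaf–Witten theory with finite gauge group $D$ and cocycle $\omega$. The gauging theorem of Müller's thesis ([M, §4.2.3], [MS, Theorem 3.24]) formalises ideas of Kapustin and Thorngren [KT]. It says that if $\omega$ extends to a cocycle $\widehat\omega$ on an extension
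$$1\to D\to\widehat G\xrightarrow{\lambda}G\to1,\tag{1}$$
then the symmetry induced by $\widehat\omega$ can be gauged. The remark following that theorem in [M] leaves open whether gauging is impossible when no $\widehat\omega$ exists.

The strongest related results I know are of two kinds.

* Lan–Kong–Wen [LKW], Lan–Wen [LW] and Johnson-Freyd [JF] classify four-dimensional topological orders. Décoppet and Yu [DY] classify their enrichments by a finite symmetry group. These results start from a higher fusion category of extended operators, which is not part of the data of a $T$-theory.
* For non-extended theories, Reutter [R] shows that semisimple four-dimensional theories give stable diffeomorphism invariants. Reutter and Schommer-Pries [RS] construct general finite path integral theories. They determine what these detect, and show that their defining data can be recovered from their partition functions. McNamara and Wang [MW] show that unitary theories are determined by their partition functions. None of these results says that an abstract theory is a gauge theory.

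### New results

Put $B=BSO\times T$. A manifold $W$ over $T$ has a map $\nu_W:W\to B$ whose first component classifies the stable normal bundle. A **gerbe** is a fibration $Q\to B$ with fibre $BK$, where $K$ is a finite group. Let $\Omega_n[Q]$ be the bordism group of closed $n$-manifolds over $T$ with a lift of $\nu$ to $Q$.

A **pair** $(Q,\alpha)$ is a gerbe with a character $\alpha:\Omega_n[Q]\to\mathbb C^\times$. Pairs are equivalent if a fibre homotopy equivalence matches their characters. A pair defines a $T$-theory $Z_{Q,\alpha}$, recalled in §2, with partition function
$$Z_{Q,\alpha}(M)=\sum_{\text{lifts }f}\frac{\alpha(M,f)}{|\mathrm{Aut}f|}.$$
If $Q=BSO\times X$ for a fibration $X\to T$, then $\Omega_n[Q]=\Omega_n^{SO}(X)$ and we write $Z_{X,\alpha}$. The case $BD\to\mathrm{pt}$ is $Z_{D,\omega}$. The case $B\widehat G\to BG$, $\alpha=\widehat\omega$, is the gauging constructed in [M, MS].

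Consider three conditions on the underlying theory.

* **(H1)** $\dim Z_0(S^{n-1})=1$.
* **(H2)** $Z_0(S^k\times D^{n-k})=Z_0(D^{k+1}\times S^{n-k-1})$ in $Z_0(S^k\times S^{n-k-1})$, for $2\le k\le n-3$.
* **(H3)** $Z_0(S^2\times S^{n-2})=Z_0(S^n)$.

**Theorem A.** The assignment $(Q,\alpha)\mapsto Z_{Q,\alpha}$ is a bijection from equivalence classes of pairs to isomorphism classes of $T$-theories satisfying (H1)–(H3). Such a theory is determined by its partition function.

The new content is surjectivity. We do not assume unitarity, semisimplicity, or any extension to higher codimension.

**Theorem B.** Let $D$ and $G$ be finite groups.

(a) Let $\omega$ be a character of $\Omega_n^{SO}(BD)$. The $BG$-theories with underlying theory $Z_{D,\omega}$ are, up to isomorphism, exactly the theories $Z_{B\widehat G,\alpha}$, where $\widehat G$ is an extension (1) and $\alpha$ is a character of $\Omega_n^{SO}(B\widehat G)$ restricting to $\omega$. Two of these are isomorphic exactly when a group isomorphism over $G$ matches their characters. Thus an internal symmetry can be gauged if and only if it is isomorphic to one induced by such a $(\widehat G,\alpha)$. The same classification holds for any target $T$, with extensions replaced by fibrations $X\to T$ with fibre $BD$.

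(b) A given extension admits such an $\alpha$ if and only if $\omega$ is trivial on
$$\ker\big(\Omega_n^{SO}(BD)\to\Omega_n^{SO}(B\widehat G)\big).$$
For a cocycle $\omega$ and $n=4,5$, this is equivalent to the existence of $\widehat\omega$. For $n=7$ it is strictly weaker.

(c) Let $\omega$ be a cocycle. Suppose an internal symmetry is geometric with outer action $\kappa:G\to\mathrm{Out}(D)$. (This is defined in §7 and includes the kinematical symmetries constructed in [M, MS].) If any $BG$-theory gauges it, then some extension with outer action $\kappa$ satisfies the condition in (b).

For example, let $n=4$ or $5$, and suppose $H^2(G;\text{centre of }D)=0$. Then $\kappa$ determines the extension, so the absence of $\widehat\omega$ rules out every gauging.

**Corollary C.** Let $n=4$. Every $T$-theory with $\dim Z_0(S^3)=1$ and $Z_0(S^2\times S^2)\ne0$ is the tensor product of some $Z_{Q,\alpha}$ with an Euler theory $W\mapsto z^{\chi(W)}$. Every semisimple four-dimensional oriented TQFT over $\mathbb C$ is a finite direct sum of such theories.

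*Proof.* Condition (H2) is empty. Tensoring with an Euler theory multiplies $Z_0(S^2\times S^2)/Z_0(S^4)$ by $z^2$, so (H3) can be arranged. (We see in §3 that $Z_0(S^4)\neq 0$.)

Semisimple means that the algebras $Z(S^3)$ and $Z(S^2\times S^1)$ are semisimple. Reutter [R] proves that such a theory is a finite direct sum of theories with $\dim Z(S^3)=1$ and $Z(S^2\times S^2)\ne0$. ∎

By [R], this covers all unitary theories and all once-extended theories with values in linear categories. Section 7 also treats anomalous symmetries. Our method does not apply when $n=3$.

The proof uses Kreck's modified surgery [K] and Lovász's homomorphism counting [L], both of which also appear in [RS]. The reconstruction is modelled on characterisations of graph homomorphism functions [FLS, S]. The last step is Tannakian, as in [MW].

## 2. Preliminaries

### Spaces over $B$

All spaces and maps in §§2–6 are over $B$, in the homotopical sense. Base points lie over the base point of $B$. Call $Y$ **small** if it is connected and has the homotopy type of a complex with finite 2-skeleton. Gerbes are small, since their base and fibre are. A map of connected spaces is **2-connected** if it is bijective on $\pi_1$ and surjective on $\pi_2$.

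Put $K(Y)=\pi_2(B,Y)$, the fundamental group of the homotopy fibre of $Y\to B$. Let $\mathcal N(Y)$ be the set of $\pi_1Y$-invariant subgroups of $K(Y)$. These subgroups are normal. By the exact sequence of a triple, 2-connected maps induce isomorphisms on $K$.

For a finite family $S$ in $K(Y)$, let $Y/S$ be the space over $B$ obtained by attaching one 2-cell for each member of $S$. Then $K(Y/S)=K(Y)/\langle S\rangle$, where $\langle S\rangle$ is the smallest member of $\mathcal N(Y)$ containing $S$.

**Lemma 1.** A $\pi_1$-surjective map $Y\to Y'$ of small spaces extends to a 2-connected map $Y/S\to Y'$ for some finite $S$.

*Proof.* Both fundamental groups are finitely presented, so finitely many 2-cells make the map bijective on $\pi_1$. The relative chain complex of the universal covers then has $H_0=H_1=0$, and is finitely generated free in degrees at most 2. Its 2-cycles therefore form a direct summand of its 2-chains. Hence the relative $\pi_2=H_2$ is a finitely generated module. Attach a 2-cell for each generator. ∎

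Let $Q$ be a gerbe, and let $\mathrm{Lift}(Y,Q)$ be the space of lifts of $Y\to B$ to $Q$. Obstruction theory gives the following facts for small $Y$.

* A 2-connected map induces an equivalence on $\mathrm{Lift}(-,Q)$.
* Based lifts form, up to homotopy, a finite set $\mathrm{Hom}(Y,Q)$.
* $\mathrm{Hom}(Y/S,Q)$ is the subset of lifts for which $K(Y)\to K(Q)$ kills $S$.

Write $\int$ for the sum over the components of a finite groupoid, weighted by $1/|\mathrm{Aut}|$. The set $\mathrm{Hom}(Y,Q)$ is the fibre of $\mathrm{Lift}(Y,Q)\to BK(Q)$, so
$$\int_{\mathrm{Lift}(Y,Q)}=\frac1{|K(Q)|}\sum_{\mathrm{Hom}(Y,Q)}.\tag{2}$$

Call a small space $Y$ **full** if $\pi_1Y\to\pi_1B$ is onto. Suppose $Y$ is full and $N\in\mathcal N(Y)$ has finite index. Attach 2-cells to kill $N$, then higher cells to kill $\pi_i(B,Y)$ for $i\ge3$. The result is a gerbe $Y/N$ with $K(Y/N)=K(Y)/N$. The map $Y\to Y/N$ is $\pi_1$-surjective, and is universal among based maps to gerbes that kill $N$. A map of gerbes that is bijective on $K$ is an equivalence.

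### Bordism sets

Let $\Sigma$ be an object of $\mathrm{Cob}_n(T)$. Consider pairs $(W,f)$, where $W:\varnothing\to\Sigma$ and $f$ lifts $\nu_W$ to $Y$. Identify $(W,f)$ and $(W',f')$ if $f$ and $f'$ extend to a lift on an $(n+1)$-manifold over $T$ with boundary $-W\cup(\Sigma\times I)\cup W'$. Here the map to $T$ must be constant along $I$, but the lift need not be.

Call the set of classes $\Omega_\Sigma[Y]$. The group $\Omega_n[Y]=\Omega_\varnothing[Y]$ acts on it by disjoint union, written $+$. We omit pushforwards along evident maps.

### Finite path integrals

We use the construction of [RS, §§3–4], which generalises [FQ]. A character $\alpha$ is the partition function of an invertible theory $L_\alpha$ of manifolds with lifts to $Q$, valued in super lines. Integrating over lifts gives a super-valued $T$-theory with
$$Z_{Q,\alpha}(\Sigma)=\bigoplus_{\xi\in\pi_0\mathrm{Lift}(\Sigma,Q)}L_\alpha(\Sigma,\xi)_{\mathrm{Aut}\,\xi},\qquad Z_{Q,\alpha}(W)=\int_fL_\alpha(W,f)$$
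for $W:\varnothing\to\Sigma$. The subscript denotes coinvariants.

Say that a theory $Z$ has **integral form $(Q,\alpha)$** if there are functions $\Lambda_\Sigma:\Omega_\Sigma[Q]\to Z(\Sigma)$ such that
$$\Lambda_\varnothing=\alpha,\qquad\Lambda_\Sigma(y+w)=\alpha(y)\Lambda_\Sigma(w),\qquad Z(W)=\int_{f\in\mathrm{Lift}(W,Q)}\Lambda_\Sigma[W,f]\tag{3}$$
for all connected $W:\varnothing\to\Sigma$. By construction, $Z_{Q,\alpha}$ has this form.

**Lemma 2.** The theory $Z_{Q,\alpha}$ takes values in ordinary vector spaces and satisfies (H1)–(H3).

*Proof.* Extend a lift $\xi$ on $\Sigma$ over $\Sigma\times D^2$. Its restriction to $\Sigma\times S^1$ gives a loop in $\mathrm{Lift}(\Sigma,Q)$, whose supertrace on $L_\alpha(\Sigma,\xi)$ is $\alpha(0)=1$. If that line is odd, the loop acts by $-1$, so the coinvariants vanish.

We have $\mathrm{Lift}(S^{n-1},Q)\simeq\mathrm{Lift}(D^n,Q)\simeq BK(Q)$, and the disc trivialises the line bundle on this space. This gives (H1).

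The two manifolds in (H2) are simply connected, and are framed bordant relative to the boundary through the handle $D^{k+1}\times D^{n-k}$. So they represent the same class in $\Omega_\Sigma[\mathrm{pt}]$ by 2-connected maps, and (3) gives equal values. The same argument proves (H3), since both manifolds there are simply connected framed boundaries. ∎

## 3. Surgery

In §§3–5, fix a $T$-theory $Z$ satisfying (H1)–(H3). The Frobenius algebra $Z_0(S^{n-1})$ is one-dimensional, so its unit and counit are nonzero. Thus $t=Z_0(S^n)^{-1}$ is defined, and
$$Z_0(D^1\times S^{n-1})=t\,Z_0(S^0\times D^n).$$
Every surgery below comes with an extension over its trace of the map to $T$.

Let $W$ be connected and $\gamma\in K(W)$. Represent $\gamma$ by an embedded interior circle with a null-homotopy in $B$. Since $\pi_1SO(n-1)\cong\pi_2BSO$, the null-homotopy determines a normal framing. Let $W_\gamma$ be the result of the corresponding surgery. It depends only on $\gamma$, because for $n\ge4$ a homotopy between embedded circles can be perturbed to an isotopy.

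Define $W_S$ similarly for a finite family $S$. The trace of this surgery is equivalent to $W/S$ over $B$. It is obtained from $W_S$ by attaching $(n-1)$-cells, so $W_S\to W/S$ is 2-connected.

**Lemma 3.**

1. Surgery on a 0-sphere multiplies $Z(W)$ by $t$.
2. Surgery on a $k$-sphere, for $2\le k\le n-3$, preserves $Z(W)$.
3. If $\gamma=1$ in $K(W)$, then $Z(W_\gamma)=Z(W)$.

*Proof.* A handle is contractible, so we may homotope the map to $T$ to be constant on it. Then (1) follows from the displayed relation and (2) from (H2). In (3), $W_\gamma=W\#(S^2\times S^{n-2})$ with constant map on the second summand. Apply (1) and (H3). ∎

**Proposition 4.** Let $Y$ be small. Every $w\in\Omega_\Sigma[Y]$ has a representative $(W,f)$ with $W$ connected and $f$ 2-connected. The vector
$$F(Y,w):=t\,Z(W)\in Z(\Sigma)$$
does not depend on this representative.

*Proof.* Start with a nonempty representative. Surgeries on 0-spheres make it connected and $\pi_1$-surjective. Then take $S$ from Lemma 1 and replace $W$ by $W_S$.

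Let $V$ be a bordism between two such representatives $W$ and $W'$. The same surgeries in the interior of $V$ make $V\to Y$ 2-connected. The inclusions of $W$ and $W'$ in $V$ are then isomorphisms on $\pi_1$ and on $K$.

Since $\dim V\ge5$, handle trading [Wa] gives a handle decomposition of $V$ relative to $W$ with indices between $2$ and $n-1$. Explicitly, one cancels the handles of index $0$ and $n+1$, trades 1-handles for 3-handles, and dually trades $n$-handles for $(n-2)$-handles.

Each 2-handle is attached along an element of $K(W)$ that dies in $K(V)$, and is therefore trivial. Such a surgery leaves $K$ unchanged, so Lemma 3(3) applies to the 2-handles one after another. The same holds for the $(n-1)$-handles, viewed as 2-handles on $W'$. Lemma 3(2) covers all the remaining handles. Hence $Z(W)=Z(W')$. ∎

The function $F$ has four properties.

* **(F1)** $F(Y',g_*w)=F(Y,w)$ if $g:Y\to Y'$ is 2-connected.
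* **(F2)** $F(W/S,[W])=tZ(W_S)$ for connected $W$.
* **(F3)** $F(Y/S,w)$ depends on $S$ only through $\langle S\rangle$.
* **(F4)** $F(Y\vee Y',w+w')=F(Y,w)F(Y',w')$ if one of $w,w'$ is a closed class.

The first two follow from the definition. For (F3), adjoining an element of $\langle S\rangle$ to $S$ wedges on a 2-sphere, and collapsing that sphere is a 2-connected map over $B$. For (F4), the connected sum of 2-connected representatives is a 2-connected representative; apply Lemma 3(1).

Finally, let $Y$ be a wedge of $r$ circles with any map to $B$. Performing $r$ surgeries on 0-spheres in $S^n$ gives
$$F(Y,0)=t^r.\tag{4}$$

## 4. A pigeonhole relation

Topologise $\mathcal N(Y)$ as a closed subset of $\{0,1\}^{K(Y)}$. Let $e_S(N)$ be $1$ if $S\subset N$ and $0$ otherwise. The functions $e_S$ span the locally constant functions. Those with distinct $\langle S\rangle$ are linearly independent: evaluate a relation at a minimal $\langle S\rangle$ occurring in it.

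By (F3), there is therefore a linear map $\mu_{Y,w}$ from locally constant functions to $Z(\Sigma)$ with
$$\mu_{Y,w}(e_S)=F(Y/S,w).$$

**Naturality.** Let $g:Y\to Y'$ be a $\pi_1$-surjective map of small spaces. By Lemma 1, $\mathcal N(Y')$ is an open and closed subset $\{N\supset S\}$ of $\mathcal N(Y)$. By (F1), $\mu_{Y',g_*w}$ is the restriction of $\mu_{Y,w}$ to this subset.

For $\gamma\in K(Y)^r$ and a partition $P$ of $\{1,\dots,r\}$, put
$$\delta^\gamma_P=\prod_{i<j,\ i\sim j}e_{\gamma_i^{-1}\gamma_j}\prod_{i<j,\ i\not\sim j}\big(1-e_{\gamma_i^{-1}\gamma_j}\big).$$
Its value at $N$ is $1$ exactly when the cosets $\gamma_iN$ have equality pattern $P$. Write $\delta^\gamma$ when $P$ is the partition into singletons.

**Proposition 5.** There is an integer $b$ such that $\mu_{Y,w}(\delta^\gamma)=0$ for all $\Sigma$, all small $Y$, all $w\in\Omega_\Sigma[Y]$, and all $\gamma\in K(Y)^{b+1}$.

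*Proof.* Let $U_r$ be the boundary connected sum of $r$ copies of $S^1\times D^{n-1}$, with constant map to $T$. Its framed core circles give elements $x_1,\dots,x_r\in K(U_r)$. Define vectors in $Z_0(\partial U_r)$ by
$$v_P=\mu_{U_r,[U_r]}(\delta_P^x),\qquad v_r=\mu_{U_r,[U_r]}(\delta^x).$$

Let $W$ be connected and $\gamma\in K(W)^r$. Embed a wedge of circles representing the $\gamma_i$, and thicken it using their framings. Use their null-homotopies to make the map to $T$ constant on the thickening. This embeds $U_r$ in the interior of $W$, with $x_i\mapsto\gamma_i$.

The complement is a bordism $C:\partial U_r\to\partial W$. Gluing on $C$ takes surgery along words in the $x_i$ to surgery along the same words in the $\gamma_i$. By (F2),
$$Z(C)\,v_P=\mu_{W,[W]}(\delta_P^\gamma).\tag{5}$$
By Proposition 4 and naturality, it suffices to show that some $v_k$ is zero.

Suppose that every $v_k$ is nonzero. We claim that for each $r$ the vectors $v_P$ are linearly independent. Given a nontrivial relation $\sum c_Pv_P=0$, choose a maximally coarse $P_0$ with $c_{P_0}\ne0$. Number its blocks $1,\dots,k$, and apply (5) with $W=U_k$ and $\gamma_i=x_{\mathrm{block}(i)}$. Then $v_{P_0}$ maps to $v_k$, while $v_P$ maps to zero unless $P$ is at least as coarse as $P_0$. Thus $c_{P_0}v_k=0$, which is impossible. This proves the claim.

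There are at least $k^{r-k}$ partitions for each $k\le r$. So $\dim Z_0(\partial U_r)$ grows faster than every exponential in $r$.

On the other hand, $\partial U_r=\#^r(S^1\times S^{n-2})$. Let $H$ be $S^1\times S^{n-2}$ with two discs removed. Then
$$\dim Z_0(\partial U_r)=Z_0(S^1\times\partial U_r)$$
is a fixed matrix coefficient of the $r$-th power of the operator $Z_0(S^1\times H)$ on $Z_0(S^1\times S^{n-2})$. It grows at most exponentially, a contradiction. ∎

For a gerbe $Q$, define
$$m(Q,w)=\sum_{S\subset K(Q)\setminus\{1\}}(-1)^{|S|}F(Q/S,w).\tag{6}$$
This is the mass that $\mu_{Q,w}$ gives to the trivial subgroup.

**Corollary 6.** If $|K(Q)|>b$, then $m(Q,w)=0$. If $Y$ is full and $\varphi$ is locally constant, then
$$\mu_{Y,w}(\varphi)=\sum_{N\text{ of finite index}}\varphi(N)\,m(Y/N,w),\tag{7}$$
with only finitely many nonzero terms.

*Proof.* Applying Proposition 5 to $Y/S$ gives $\mu_{Y,w}(e_S\delta^\gamma)=0$. So $\mu_{Y,w}$ kills the ideal generated by the $\delta^\gamma$ with $\gamma\in K(Y)^{b+1}$.

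The common zero set of these functions is the closed set $\mathcal N_b$ of subgroups of index at most $b$. By compactness, every locally constant function vanishing on $\mathcal N_b$ belongs to the ideal. This proves the first assertion.

If $N$ has finite index, naturality for $Y\to Y/N$ shows that $N$ is an isolated point with mass $m(Y/N,w)$. Hence $\mathcal N_b$ is compact and discrete, so finite. Formula (7) follows. ∎

## 5. Reconstructing the gerbe and the character

**Proposition 7.** The theory $Z$ has integral form $(Q,\alpha)$ for some pair.

*Proof.* **Step 1: a product formula.** Let $Y$ be small and $Q$ a gerbe. Take classes $y$ over $Y$ and $w$ over $Q$, one closed and the other with boundary $\Sigma$. By (F4) and (6),
$$F(Y,y)\,m(Q,w)=\mu_{Y\vee Q,\,y+w}\Big(\prod_{k\in K(Q)\setminus\{1\}}(1-e_k)\Big).$$
By (7), this equals $\sum_Nm\big((Y\vee Q)/N,\,y+w\big)$. The sum is over the finite-index $N$ for which $K(Q)\to K(Y\vee Q)/N$ is injective.

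Suppose that $m(Q',-)$ vanishes on $\Omega_\Sigma[Q']$ whenever $|K(Q')|>|K(Q)|$. Then only those $N$ contribute for which $Q\to(Y\vee Q)/N$ is an equivalence. These $N$ correspond bijectively to elements $f\in\mathrm{Hom}(Y,Q)$. Indeed, $f$ gives the kernel on $K$ of $(f,\mathrm{id}):Y\vee Q\to Q$, and $N$ gives the composite $Y\to(Y\vee Q)/N\simeq Q$. Therefore
$$F(Y,y)\,m(Q,w)=\sum_{f\in\mathrm{Hom}(Y,Q)}m(Q,f_*y+w).\tag{8}$$

**Step 2: the gerbe.** Fix any $\Sigma$ for which some $m(Q,w)$ is nonzero. Among such $(Q,w)$, choose one with $|K(Q)|$ maximal; this is possible by Corollary 6. Apply (8) with $Y=S^1$ mapped constantly to $B$, and $y=0$. By (4),
$$t\,m(Q,w)=|K(Q)|\,m(Q,w).$$
So the maximum equals $t$, whatever $\Sigma$ is.

The empty manifold is one such $\Sigma$. To see this, apply (4) and (7), with $\varphi=1$, to a wedge of circles generating $\pi_1B$.

We may thus fix a gerbe $Q$ with $|K(Q)|=t$ such that $m(Q,-)$ is not identically zero on $\Omega:=\Omega_n[Q]$. For this $Q$, formula (8) holds for every $\Sigma$. Write $m_\Sigma$ for the function $m(Q,-)$ on $\Omega_\Sigma[Q]$.

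**Step 3: the character.** Let $A\subset\mathrm{Hom}(Q,Q)$ be the finite group of based self-equivalences. Apply (8) with $Y=Q/S$ and take the alternating sum (6). Only maps that are injective on $K(Q)$ survive, so
$$m_\varnothing(y)\,m_\Sigma(w)=\sum_{a\in A}m_\Sigma(a_*y+w)\qquad(y\in\Omega).$$

The group algebra $\mathbb C[\Omega]$ acts by translation on functions on $\Omega_\Sigma[Q]$. Let $J$ be the ideal generated by the elements
$$\sum_{a\in A}[a_*y]-m_\varnothing(y)\qquad(y\in\Omega).$$
It annihilates every $m_\Sigma$. It is proper because $m_\varnothing\ne0$.

The fibre of $Q\to B$ is rationally acyclic. The Thom isomorphism therefore gives
$$\Omega_n[Q]\otimes\mathbb Q\cong\Omega_n[B]\otimes\mathbb Q.\tag{9}$$
Hence $a_*y-y$ is always torsion, and each $y$ has a positive multiple $ky$ fixed by $A$. In $R=\mathbb C[\Omega]/J$, the element $[y]^k$ is then a scalar. This scalar is nonzero because $[y]$ is a unit.

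So $R$ is a directed union of finite products of copies of $\mathbb C$. In particular, it is reduced and each prime ideal has quotient $\mathbb C$.

The homomorphisms $R\to\mathbb C$ are the characters $\alpha$ of $\Omega$ satisfying
$$m_\varnothing=\sum_{a\in A}\alpha\circ a_*.\tag{10}$$
By linear independence of characters, these form a single $A$-orbit. Let $s$ be its size and fix a member $\alpha$. Then $R\cong\mathbb C^s$.

**Step 4: the integral formula.** Since $R\cong\mathbb C^s$, there is a unique decomposition $m_\Sigma=\sum_\beta m_\Sigma^\beta$, indexed by this orbit, with
$$m_\Sigma^\beta(y+w)=\beta(y)\,m_\Sigma^\beta(w).$$
By naturality, $m_\Sigma$ is $A$-invariant. Uniqueness then gives $m_\Sigma^{\alpha\circ a_*}=m_\Sigma^\alpha\circ a_*$.

Let $W:\varnothing\to\Sigma$ be connected. Apply (8) with $Y=W$, $y=[W]$ and $w=0$. By (10), $m_\varnothing(0)=|A|$. Since $A$ permutes $\mathrm{Hom}(W,Q)$, we get
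$$t\,|A|\,Z(W)=\sum_fm_\Sigma[W,f]=s\sum_fm_\Sigma^\alpha[W,f].$$
Put $\Lambda_\Sigma=(s/|A|)\,m_\Sigma^\alpha$. Equation (10) gives $\Lambda_\varnothing=\alpha$. Equation (2), with $t=|K(Q)|$, now gives (3). ∎

## 6. Proof of Theorem A

**Lemma 8.** Let $Z$ satisfy (H1) and have integral form $(Q,\alpha)$. Let $v$ be a linear combination of bordisms $\varnothing\to\Sigma$. If $Z(u)Z(v)=0$ for every bordism $u:\Sigma\to\varnothing$, then $Z(v)=0$.

*Proof.* We may assume $\Sigma\ne\varnothing$. By Lemma 3(1), which uses only (H1), we may write $v=\sum c_iW_i$ with each $W_i$ connected.

For each component $\xi$ of $\mathrm{Lift}(\Sigma,Q)$ that bounds, fix a manifold $w_\xi$ with a lift to $Q$ and boundary $(\Sigma,\xi)$. Put
$$\psi_i^\pm(\xi)=\int_f\alpha\big((W_i,f)\cup-w_\xi\big)^{\pm1},$$
integrating over the homotopy fibre of $\mathrm{Lift}(W_i,Q)\to\mathrm{Lift}(\Sigma,Q)$ at $\xi$.

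A lift on $W_i\cup-W_j$ is a pair of lifts $f,f'$ identified along $\Sigma$. Its bordism class is $[f\cup-w_\xi]-[f'\cup-w_\xi]$. Integrating (3) fibrewise therefore gives
$$Z(W_i)=\sum_\xi\frac{\psi_i^+(\xi)\,\Lambda_\Sigma(w_\xi)}{|\mathrm{Aut}\,\xi|},\qquad Z(W_i\cup-W_j)=\sum_\xi\frac{\psi_i^+(\xi)\,\psi_j^-(\xi)}{|\mathrm{Aut}\,\xi|}.$$

By (9), the character $|\alpha|$ is pulled back from a positive character of $\Omega_n[B]$. In that group,
$$[W_j\cup-w_\xi]=[W_j\cup-W_1]+[W_1\cup-w_\xi].$$
Since $\alpha^{-1}=|\alpha|^{-2}\bar\alpha$, there are positive numbers $p_j$ and $q_\xi$ with $\psi_j^-(\xi)=p_jq_\xi\overline{\psi_j^+(\xi)}$. The hypothesis now yields
$$0=\sum_{i,j}c_i\,\bar c_j\,p_j^{-1}Z(W_i\cup-W_j)=\sum_\xi\frac{q_\xi}{|\mathrm{Aut}\,\xi|}\Big|\sum_ic_i\psi_i^+(\xi)\Big|^2.$$
Every term vanishes, so $Z(v)=0$. ∎

**Surjectivity.** Let $Z$ satisfy (H1)–(H3). Take $(Q,\alpha)$ from Proposition 7 and put $Z'=Z_{Q,\alpha}$. By (3), $Z$ and $Z'$ have the same partition function.

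Let $\mathcal C$ be the $\mathbb C$-linearisation of $\mathrm{Cob}_n(T)$, with finite direct sums adjoined. Call a morphism $v$ *negligible* if $\operatorname{tr}Z(uv)=0$ for all $u$ in the opposite direction. This depends only on the partition function. By duality and Lemma 8, the kernels of $Z$ and $Z'$ both equal the ideal $\mathcal I$ of negligible morphisms.

Through $Z$, each endomorphism algebra of $\mathcal C/\mathcal I$ is an algebra of matrices with nondegenerate trace form. Its radical lies in the kernel of that form, so it is semisimple. An idempotent-complete linear category whose endomorphism algebras are finite-dimensional and semisimple is semisimple abelian [J, Lemma 2].

The idempotent completion of $\mathcal C/\mathcal I$ is thus a semisimple rigid symmetric tensor category with $\mathrm{End}(\mathbf 1)=\mathbb C$. Both $Z$ and $Z'$ extend to fibre functors on it. Any two neutral fibre functors on a neutral Tannakian category over an algebraically closed field are isomorphic [Wi, Corollary 1.2]. Hence $Z\cong Z'$.

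**Injectivity** (compare [RS]). Suppose $Z_{Q,\alpha}$ and $Z_{Q',\alpha'}$ have the same partition function. Their values on $S^n$ give $|K(Q)|=|K(Q')|$. By (2) and (3), for small $Y$ and $y\in\Omega_n[Y]$,
$$\sum_{f\in\mathrm{Hom}(Y,Q)}\alpha(f_*y)=F(Y,y)=\sum_{f\in\mathrm{Hom}(Y,Q')}\alpha'(f_*y).$$
Take $Y=Q/S$ and form the alternating sum (6). Only equivalences survive on either side. By linear independence of characters, $\alpha=\alpha'\circ f_*$ for some equivalence $f:Q\to Q'$. Together with Lemma 2, this proves Theorem A. ∎

## 7. Gauging

### Proof of Theorem B(a)

Suppose $Z_0\cong Z_{D,\omega}$. Conditions (H1)–(H3) concern only $Z_0$, so they hold by Lemma 2. Thus $Z\cong Z_{Q,\alpha}$. Uniqueness for $T=\mathrm{pt}$ shows that the restriction of $(Q,\alpha)$ to $BSO$ is equivalent to $(BSO\times BD,\omega)$.

Fibrations with fibre $BD$ are classified by the 2-type $E=B\mathrm{Aut}(BD)$. So $Q$ gives a map from $T$ to the component of constant maps in $\mathrm{Map}(BSO,E)$. Based maps from a simply connected space to a 2-type form a homotopy discrete space. That component is therefore equivalent to $E$.

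It follows that $Q\simeq BSO\times X$ for a fibration $X\to T$ with fibre $BD$. Equivalences of such gerbes come from equivalences over $T$, because $BSO\times X\to X$ is 2-connected.

When $T=BG$, we have $X\simeq B\widehat G$ for an extension (1), and equivalences over $T$ come from group isomorphisms over $G$. Conversely, the underlying theory of $Z_{X,\alpha}$ is $Z_{D,\omega}$ by construction. ∎

### Proof of Theorem B(b)

The first assertion holds because $\mathbb C^\times$ is divisible. For the same reason, a cocycle $\omega$ extends exactly when it is trivial on $\ker(H_n(D)\to H_n(\widehat G))$. For $n=4,5$, we show that the bordism kernel maps onto this kernel.

**The case $n=4$.** The Atiyah–Hirzebruch spectral sequence gives $\widetilde\Omega_4^{SO}(X)\cong H_4(X)$, which settles this case.

**The case $n=5$.** The same spectral sequence gives a natural exact sequence
$$H_6(X)\to H_1(X)\xrightarrow{\times\mathbb{CP}^2}\widetilde\Omega_5^{SO}(X)\to H_5(X)\to0.$$
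For $X=BG$, the map $\times\mathbb{CP}^2$ is injective. Indeed, a nonzero element of $H_1(G)$ survives in a cyclic quotient, and cyclic groups have $H_6=0$.

Let $h\in H_5(D)$ die in $H_5(\widehat G)$, and lift it to $x\in\widetilde\Omega_5^{SO}(BD)$. The image of $x$ over $B\widehat G$ is $g\times\mathbb{CP}^2$ for some $g\in H_1(\widehat G)$. It dies over $BG$, so $g$ dies in $H_1(G)$. Hence $g$ comes from some $g'\in H_1(D)$. Then $x-g'\times\mathbb{CP}^2$ lifts $h$ and lies in the bordism kernel.

**The case $n=7$.** We use Thom's example [Th]. Let $H$ be the Heisenberg group over $\mathbb F_3$. Put $\widehat G=H\times\mathbb Z/3$, let $D\cong(\mathbb Z/3)^2$ be its centre, and let $G=\widehat G/D$.

Let $a_1,a_2\in H^1(D;\mathbb F_3)$ be the coordinates, and $x_i=\beta a_i$ their Bocksteins. Set
$$u=P^1\beta(a_1a_2)=x_1^3a_2-a_1x_2^3,\qquad\omega=e^{2\pi iu/3}.$$
On a closed oriented 7-manifold, Wu's formula gives $u=\pm p_1\beta(a_1a_2)=\pm\beta(p_1a_1a_2)$, which integrates to zero. So $\omega$ is trivial as a bordism character, and $\alpha=1$ extends it.

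If $\omega$ extended as a cohomology class, so would $\beta u=x_1^3x_2-x_1x_2^3$. By the Künneth formula, $x_1$ would then extend from the centre of $H$ to $H$.

In the spectral sequence of that central extension, $a_1$ transgresses to $c_1c_2$, where $c_1,c_2$ is a basis of $H^1(G;\mathbb F_3)$. Since $c_1c_2\cdot H^1=0$, we have $E_3^{3,0}=H^3(G;\mathbb F_3)$. So $x_1$ transgresses to $\pm\beta(c_1c_2)\ne0$ and does not extend. ∎

### Proof of Theorem B(c)

Call an automorphism of $Z_{D,\omega}$ **geometric over** $a\in\mathrm{Aut}(D)$ if it transports bundles along $a$ and multiplies by the integral of a cochain $\Phi$ whose coboundary is the difference of $\omega$ and $a^*\omega$. Equivalently, $(\omega,\Phi)$ is a cocycle on the mapping torus of $Ba$, and the automorphism is the monodromy of the resulting $S^1$-theory.

An internal symmetry is **geometric with outer action $\kappa$** if each $g\in G$ acts geometrically over a representative of $\kappa(g)$.

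Let $T'$ be a wedge of circles indexed by $G$, with its natural map $j:T'\to BG$. Glue the mapping tori for the elements of $G$ along their common fibre. This gives a fibration $X'\to T'$ with a cocycle $\omega'$.

Suppose $Z$ gauges the symmetry. Then $j^*Z$ and $Z_{X',\omega'}$ have isomorphic underlying theories, with the same action of each circle. By transversality, a closed manifold over $T'$ decomposes into pieces with constant map and cylinders running around single circles. So the two theories have the same partition function.

By (a), $Z\cong Z_{B\widehat G,\alpha}$. Uniqueness gives an equivalence $X'\simeq j^*B\widehat G$ over $T'$ that matches the characters. Use it to identify the fibre of $B\widehat G\to BG$ with $BD$. Then the extension has outer action $\kappa$, and $\alpha$ restricts to $\omega$. ∎

**Example: a symmetry with no gauging.** Any homomorphism $\kappa:G\to\mathrm{Out}(D)$ acts on the untwisted theory $Z_{D,1}$ by permuting isomorphism classes of bundles. By Theorem B, this symmetry can be gauged if and only if $\kappa$ is the outer action of an extension.

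Take $D=\langle r,s\mid r^8=s^2=1,\ srs=r^{-1}\rangle$, and let $a(r)=r^5$, $a(s)=rs$. The elements inducing $a^2$ by conjugation are $r^3$ and $r^7$, so $a$ defines an outer action of $\mathbb Z/2$. In an extension, an element inducing $a$ would have square $r^3$ or $r^7$, and that square would be fixed by $a$. But $a$ exchanges these two elements. Hence no $B(\mathbb Z/2)$-theory gauges this symmetry, in any dimension $n\ge4$.

### Anomalous symmetries

Let $\theta\in H^{n+1}(BG;\mathbb C^\times)$, with $\mathbb C^\times$ discrete. Let $T_\theta$ be the homotopy fibre of $\theta:BG\to K(\mathbb C^\times,n+1)$. A map to $T_\theta$ is a $G$-bundle with a trivialisation of $\theta$.

Define a **theory with anomaly $\theta$** to be a $T_\theta$-theory in which changing the map on a ball by $c\in\pi_nT_\theta=\mathbb C^\times$ multiplies the value by $c$. The constructions of [WWW, MS] realise an anomaly by passing to an extension on which it becomes trivial. We obtain the converse, in terms of bordism.

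**Corollary D.** The following are equivalent.

1. There is a theory with anomaly $\theta$ whose underlying theory is $Z_{D,\omega}$ for some bordism character $\omega$.
2. For some extension (1), the class $\lambda^*\theta$ is trivial on $\Omega_{n+1}^{SO}(B\widehat G)$.

*Proof.* The map $T_\theta\to BG$ is $n$-connected. So $T_\theta$ has a model with finite 2-skeleton, and each fibration $X\to T_\theta$ with fibre $BD$ is pulled back from some $B\widehat G\to BG$. Thus $X$ is the homotopy fibre of $\lambda^*\theta$.

The pair $(B\widehat G,X)$ is $n$-connected. By the Hurewicz theorem, its bordism group in degree $n+1$ is $\mathbb C^\times$. This gives an exact sequence
$$\Omega_{n+1}^{SO}(B\widehat G)\xrightarrow{\lambda^*\theta}\mathbb C^\times\xrightarrow{\ i\ }\Omega_n^{SO}(X),$$
where $i(c)$ is the sphere representing $c$.

By Theorem B(a), the candidates in (1) are the theories $Z_{X,\alpha}$. By Lemma 3(1), changing the map by $c$ multiplies their values by $\alpha(i(c))$. Since $\mathbb C^\times$ is divisible, a character with $\alpha\circ i=\mathrm{id}$ exists exactly when $i$ is injective. This is condition (2). ∎
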